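\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand\bG{{\mathbf G}}
\newcommand\bH{{\mathbf H}}
\newcommand\bX{{\mathbf X}}
\newcommand\bY{{\mathbf Y}}
\newcommand\bB{{\mathbf B}}
\newcommand\bT{{\mathbf T}}
\newcommand\bU{{\mathbf U}}
\newcommand\bP{{\mathbf P}}
\newcommand\bQ{{\mathbf Q}}
\newcommand\bL{{\mathbf L}}
\newcommand\bM{{\mathbf M}}
\newcommand\bN{{\mathbf N}}
\newcommand\bR{{\mathbf R}}
\newcommand\sfk{{\mathsf k}}
\newcommand\CC{{\mathbb C}}
\newcommand\OO{{\mathbb O}}
\newcommand\mf{\mathfrak}
\newcommand\WF{{}^{\bar{\mathsf k}}\mathrm{WF}}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\Ind{\mathrm{Ind}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

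\title{The Arthur type of a $p$-adic $G$-variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bG$ be a split reductive group over a $p$-adic field $\sfk$, acting on a smooth irreducible variety $\bX$. We prove that the unramified representations in the support of $L^2(\bX(\sfk))$ are all of Arthur type and share one Arthur $\mathrm{SL}(2)$, which we determine. This settles Clozel's conjecture for $L^2(G/H)$, and the unramified part of the weak local conjecture of Sakellaridis and Venkatesh. For $\mathrm{GL}(n)$ the conclusion also holds for ramified representations. The proof recognizes Arthur type by comparing the size of a representation with the decay of its matrix coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a finite extension $\sfk$ of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field of order $q$. We place no restriction on $p$. Let $\bG$ be a split connected reductive group over $\sfk$, and let $G^\vee$ be its complex dual group. Boldface letters denote varieties and the corresponding plain letters denote their $\sfk$-points, so that $G=\bG(\sfk)$. For each nilpotent orbit $\OO^\vee\subset\mf g^\vee$ we choose an $\mf{sl}(2)$-triple $(e^\vee,h^\vee,f^\vee)$ with $e^\vee\in\OO^\vee$.

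\begin{definition}\label{def:type}
An irreducible unramified representation of $G$ is \emph{of Arthur type $\OO^\vee$} if its Satake parameter is conjugate to $sq^{h^\vee/2}$, where $s$ lies in a compact subgroup of the centralizer of the triple.

An arbitrary irreducible representation of $\mathrm{GL}(n,\sfk)$ is \emph{of Arthur type $\OO^\vee$} if its Langlands parameter comes from an Arthur parameter \cite{Ar} whose Arthur $\mathrm{SL}(2)$ corresponds to $\OO^\vee$.
\end{definition}

In both cases the representation determines the orbit. The \emph{support} of a unitary representation $\pi$ of $G$ is the set of irreducible unitary $\sigma$ such that $\|\sigma(f)\|\le\|\pi(f)\|$ for all $f\in C_c^\infty(G)$. Clozel observed that Arthur's global conjectures, together with the Burger--Sarnak method, constrain the supports of purely local representations. The basic case of his prediction is the following.

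\begin{conj}[Clozel \cite{Cl}]\label{conj:clozel}
Let $\bH\subset\bG$ be a reductive subgroup. There is a nilpotent orbit $\OO^\vee$ such that every unramified representation in the support of $L^2(G/H)$ is of Arthur type $\OO^\vee$.
\end{conj}

In particular, no unramified complementary series should occur. Clozel predicted the same for the restriction, induction and tensor product of unramified representations of Arthur type.

For $\mathrm{GL}(n)$, Venkatesh \cite{Ve} treated tensor products and subgroups embedded as diagonal blocks; see also \cite{LR}. For a spherical variety $\bX$, Sakellaridis and Venkatesh \cite[\S16.2]{SV} identified the expected orbit. They conjectured that the whole spectrum of $L^2(X)$ is described by Arthur parameters which factor through $G_X^\vee\times\mathrm{SL}(2)$, where $G_X^\vee$ is the dual group of $\bX$. Sakellaridis located the smooth unramified spectrum of a spherical variety in a translate of a complex torus \cite{Sa1}, and computed the unramified Plancherel measure under further hypotheses \cite{Sa2}. The general results we know of for non-spherical subgroups are Archimedean. Benoist and Kobayashi decided when $L^2(G/H)$ is tempered \cite{BK2,BK3,BK4}, and Harris and Oshima studied its support asymptotically \cite{HO}. To our knowledge, Conjecture \ref{conj:clozel} was open in general, even for $\bG=\mathrm{GL}(n)$.

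We prove it for every subgroup, reductive or not, and in fact for every $\bG$-variety. Let $\bX$ be a smooth, geometrically irreducible $\bG$-variety over $\sfk$, and let $L^2(X)$ be the space of square-integrable half-densities on $X$. The generic orbits of a Borel subgroup on $\bX$ determine a Levi subgroup $\bL_X\subset\bG$ and a torus $A_X^\vee$ in the center of $L_X^\vee$, see Section \ref{subsec:LST}. Let $\OO_X^\vee$ be the $G^\vee$-orbit of a principal nilpotent element of $\mf l_X^\vee$. We write $\WF$ for the geometric wavefront set and $d$ for Barbasch--Vogan duality.

\begin{theorem}\label{thm:main}
Let $\sigma$ belong to the support of $L^2(X)$, and let $h^\vee$ be attached to $\OO_X^\vee$.
\begin{itemize}
\item[(i)] $\WF(\sigma)\le d(\OO_X^\vee)$.
\item[(ii)] Each smooth matrix coefficient of $\sigma$ is bounded by a multiple of the spherical function with Satake parameter $q^{h^\vee/2}$.
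\item[(iii)] If $\sigma$ is unramified, then it is of Arthur type $\OO_X^\vee$. The element $s$ of Definition \ref{def:type} can be taken in the maximal compact subgroup of $A_X^\vee$.
\item[(iv)] If $\bG=\mathrm{GL}(n)$, then $\sigma$ is of Arthur type $\OO_X^\vee$, whether or not it is unramified.
\end{itemize}
\end{theorem}

Part (iii) contains Conjecture \ref{conj:clozel}. For spherical $\bX$, the torus $A_X^\vee$ is the image of a maximal torus of $G_X^\vee$, so (iii) also proves the weak form of the Sakellaridis--Venkatesh conjecture for unramified representations. The bound in (i) is the one that Jiang's conjecture predicts for Arthur packets of type $\OO_X^\vee$, cf.\ \cite{CK,AC}.

We deduce that a nonzero $L^2(X)$ is tempered exactly when $\bL_X$ is a torus (Corollary \ref{cor:tempered}). We also obtain Clozel's predictions on restriction, induction and tensor products for unitary degenerate principal series (Corollary \ref{cor:operations}). These include every unramified representation of Arthur type of $\mathrm{GL}(n,\sfk)$. We do not prove his predictions for the remaining representations of Arthur type of other groups. Nor do we show that ramified parameters factor through $G_X^\vee$.

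\subsection{The method and its sources}

Our starting point is the theorem of Ciubotaru, Mason-Brown and Okada \cite{CMO1} that a basic Arthur packet is cut out by an extremal condition. Its members have the smallest wavefront set that their infinitesimal character allows. We use this idea in the opposite direction. Among representations no larger than $d(\OO^\vee)$, only those of Arthur type $\OO^\vee$ can decay as fast as the spherical function of $q^{h^\vee/2}$ (Proposition \ref{prop:extremal}). Arthur type then follows from two upper bounds, and upper bounds pass from $L^2(X)$ to its support.

The bound on size adapts the orbit analysis of \cite{Sa1} and \cite{Kn3}, and an argument from \cite{MW}. The bound on decay uses the spectral radius argument of \cite{CHH} and a reduction to reductive stabilizers modelled on \cite{BK2}. The main new point is that the two bounds match. This is Proposition \ref{prop:inequality}, which we prove on the affine Grassmannian. The dimension count used there is due to Mirkovi\'c and Vilonen \cite{MV}; it was applied to spherical varieties in \cite{SW}.

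\section{Preliminaries}

Fix a split maximal torus and a Borel subgroup $\bT\subset\bB$. Let $\bU$ be the unipotent radical of $\bB$ and $W$ the Weyl group. Put $\mf a^*=X^*(\bT)\otimes\mathbb R$, and identify $\mf a^*_\CC$ with the Lie algebra of $T^\vee$. Fix an inner product on $\mf a^*$ which is the restriction of an invariant form on $\mf g^\vee$. The dominant $W$-conjugate of $\nu\in\mf a^*$ is denoted $\nu^+$.

For a standard parabolic subgroup $\bP=\bL\bU_P$, we split the half sum of the positive roots as $\rho=\rho_L+\rho_P$. Then $2\rho_L$ is the neutral element of a principal triple in $\mf l^\vee$. In particular, $-\rho_L$ is $W$-conjugate to $\rho_L$.

Lie algebras are denoted by German letters. Fix a nondegenerate invariant symmetric form $\beta$ on $\mf g$, and a field isomorphism $\bar\sfk\cong\CC$.

\subsection{Spherical functions}

Let $K$ be the hyperspecial subgroup of $G$ given by a Chevalley model containing $\bT$, and give it volume $1$. Let $\mathcal H$ be the spherical Hecke algebra of $(G,K)$. For $\lambda\in\mf a^*_\CC$, let $\chi_\lambda$ be the unramified character of $T$ with $\chi_\lambda(\varpi^y)=q^{\langle\lambda,y\rangle}$. Let $\sigma_\lambda$ be the unramified constituent of the normalized principal series $i(\chi_\lambda)$. Its Satake parameter is $q^\lambda$. Let $\varphi_\lambda$ be its spherical function, and put $\hat f(\lambda)=\int_Gf\varphi_\lambda$ for $f\in\mathcal H$.

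For a dominant cocharacter $\gamma$, write $1_\gamma$ for the characteristic function of $K\varpi^\gamma K$, and $V_\gamma$ for the irreducible $G^\vee$-module of highest weight $\gamma$.

\begin{lemma}\label{lem:spherical}
For $\nu\in\mf a^*$ and $\gamma$ dominant,
\[
\hat 1_\gamma(\nu)\ge q^{\langle\rho+\nu^+,\gamma\rangle},\qquad
0<\varphi_\nu(\varpi^\gamma)\le \dim V_\gamma\cdot q^{\langle\nu^+-\rho,\gamma\rangle}.
\]
\end{lemma}

\begin{proof}
We use two standard facts \cite[\S\S3--4]{Gr}. First, $\hat1_\gamma(\nu)=\sum_\mu c_\mu q^{\langle\nu,\mu\rangle}$, where $c_\mu\ge0$ and $c_\mu=q^{\langle\rho,\gamma\rangle}$ for $\mu\in W\gamma$. This gives the lower bounds. Second, the element of $\mathcal H$ whose transform is the character of $V_\gamma$ is pointwise at least $q^{-\langle\rho,\gamma\rangle}1_\gamma$. Hence $\hat1_\gamma(\nu)\le\dim V_\gamma\cdot q^{\langle\rho+\nu^+,\gamma\rangle}$. Now divide by $\mathrm{vol}(K\varpi^\gamma K)\ge q^{2\langle\rho,\gamma\rangle}$.
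\end{proof}

\begin{lemma}\label{lem:radius}
Let $\pi$ be a unitary representation of $G$, let $f\in\mathcal H$, and let $F_n$ be the $n$-th convolution power of $f^**f$. Suppose that $c\ge0$ and
\[\limsup_n\,\langle\pi(F_n)v,v\rangle^{1/n}\le c^2\]
for all $v$ in a set whose closed span contains $\pi^K$. Then $\|\pi(f)\|\le c$.
\end{lemma}

\begin{proof}
For the positive operator $\pi(f^**f)$, the spectral measure of each such $v$ is supported in $[0,c^2]$. The operator vanishes on the orthogonal complement of $\pi^K$.
\end{proof}

\subsection{The Levi subgroup of a $\bG$-variety}\label{subsec:LST}

Part (i) of the next theorem is the local structure theorem, see \cite{BLV}, \cite[\S2]{Kn2} or \cite[\S4]{Ti}. Part (ii) follows from Knop's description of the image of the moment map, see \cite[Satz 5.4]{Kn1} or \cite[\S8]{Ti}.

\begin{theorem}\label{thm:LST}
Let $\bX$ be a smooth irreducible $\bG$-variety over $\bar\sfk$. There exist a standard parabolic subgroup $\bP=\bL\bU_P$, a subgroup $[\bL,\bL]\subset\bL_0\subset\bL$, and an $\bL$-stable locally closed subvariety $\Sigma\subset\bX$ with the following properties.
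\begin{itemize}
\item[(i)] The action map $\bU_P\times\Sigma\to\bX$ is an open immersion. The group $\bL_0$ acts trivially on $\Sigma$, and the torus $\bL/\bL_0$ acts freely.
\item[(ii)] For each $x\in\bX$, the orthogonal complement of the stabilizer $\mf g_x$ lies in the closed set $\bG\cdot(\mf z(\mf l)+\mf u_P)$.
\end{itemize}
\end{theorem}

Write $\bX^\circ=\bU_P\Sigma$. The stabilizer in $\bP$ of a point of $\bX^\circ$ is $\bU_P$-conjugate to $\bL_0$. So a simple root belongs to $\bL$ exactly when the corresponding coordinate on $\bU/[\bU,\bU]$ is nonzero on the $\bU$-stabilizer of a generic point. Thus $\bP$ and $\bL_0$ are determined by (i). We put
\[
\bL_X=\bL,\qquad \mf a_X^*=X^*(\bL/\bL_0)\otimes\CC,\qquad A_X^\vee=\{q^\nu\mid\nu\in\mf a_X^*\}.
\]

\begin{lemma}\label{lem:orbits}
\leavevmode
\begin{itemize}
\item[(i)] $L^2(X)$ is a direct integral of representations $L^2(G/H)$, where each $\bH$ is a $\sfk$-subgroup such that $\bG/\bH$ has the same $\bP$ and $\bL_0$ as $\bX$.
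\item[(ii)] Let $\bQ$ be opposite to a standard parabolic subgroup $\bM\bN^+$, and let $\bH\subset\bQ$. Then the $\bG$-variety $\bG/\bH$ and the $\bM$-variety $\bQ/\bH$ have the same Levi subgroup.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If a $\bG$-orbit meets $\bX^\circ$, its intersection with $\Sigma$ satisfies Theorem \ref{thm:LST}(i) for that orbit. By Rosenlicht's theorem, some dense open union of such orbits has a smooth geometric quotient map over $\sfk$. Its complement has measure zero in $X$. Disintegrate along the quotient map. The $\sfk$-points of each fibre form a union of open $G$-orbits.

(ii) The map $\bN^+\times\bQ/\bH\to\bG/\bH$ is an $\bM$-equivariant open immersion. So a subvariety $\Sigma$ which satisfies Theorem \ref{thm:LST}(i) for $\bQ/\bH$ does so for $\bG/\bH$.
\end{proof}

\subsection{Wavefront sets}

Fix a nontrivial additive character $\psi$ of $\sfk$, and use $\psi\circ\beta$ to define Fourier transforms on $\mf g(\sfk)$. Near $0$, the character of an irreducible representation $\sigma$ has the Harish-Chandra--Howe expansion
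\begin{equation}\label{eq:LCE}
\Theta_\sigma\circ\exp=\sum_\OO c_\OO(\sigma)\,\hat\mu_\OO .
\end{equation}
Here $\OO$ runs over the nilpotent $G$-orbits and $\mu_\OO$ is an invariant measure on $\OO$. The notation $\WF(\sigma)\le d(\OO^\vee)$ means that every $\OO$ with $c_\OO(\sigma)\ne0$ lies in the Zariski closure of $d(\OO^\vee)$. If $\OO^\vee$ contains a principal nilpotent element of $\mf l^\vee$, this closure is $\bG\cdot\mf u_P$ \cite[Proposition A2]{BV}. For $\mathrm{GL}(n)$, the map $d$ is transposition of partitions.

\subsection{The affine Grassmannian}

In this subsection we work over $\CC$. Let $\Gr=\bG(\CC((t)))/\bG(\CC[[t]])$. For $\gamma$ dominant, the closure $\Gr^{\le\gamma}$ of the $\bG(\CC[[t]])$-orbit of $t^\gamma$ is a projective variety. For $\mu\in X_*(\bT)$, let $S_\mu$ be the $\bU(\CC((t)))$-orbit of $t^\mu$. We need the following facts, see \cite[\S3]{MV}.
\begin{itemize}
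\item The $S_\mu$ are locally closed and partition $\Gr$, and $\overline{S_\mu}=\bigcup_{\mu'\le\mu}S_{\mu'}$.
\item If $S_\mu$ meets $\Gr^{\le\gamma}$, then $\mu$ lies in the convex hull of $W\gamma$.
\item The map $v\mapsto t^\mu v$ identifies $S_\mu$ with the ind-affine variety of those $v\in\bU(\CC[t^{-1}])$ with $v(\infty)=1$.
\end{itemize}

\begin{lemma}\label{lem:chain}
An irreducible closed subvariety $Z\subset\Gr^{\le\gamma}$ meets some $S_\mu$ with $\dim Z\le\langle\rho,\gamma-\mu\rangle$.
\end{lemma}

\begin{proof}
Let $e=\dim Z$. Choose $\mu_0$ such that $Z\cap S_{\mu_0}$ is dense in $Z$. This intersection is open and affine. If $e>0$, its complement in the projective variety $Z$ is nonempty and of pure dimension $e-1$. Repeat the argument with a component of the complement. We obtain $\mu_0>\mu_1>\dots>\mu_e$ such that $Z$ meets each $S_{\mu_i}$. Hence
\[e\le\langle\rho,\mu_0-\mu_e\rangle\le\langle\rho,\gamma-\mu_e\rangle.\qedhere\]
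\end{proof}

\section{Main results}

\subsection{Arthur type as an extremal condition}

\begin{prop}\label{prop:extremal}
Let $\OO^\vee$ be a nilpotent orbit. Let $\sigma$ be an irreducible unitary representation whose smooth matrix coefficients are bounded by multiples of $\varphi_{h^\vee/2}$.
\begin{itemize}
\item[(i)] Suppose $\sigma$ is unramified with Satake parameter $sq^{h^\vee/2}$, where $s$ is semisimple and centralizes the triple. Then $s$ lies in a compact subgroup.
\item[(ii)] Suppose $\bG=\mathrm{GL}(n)$ and $\WF(\sigma)\le d(\OO^\vee)$. Then $\sigma$ is of Arthur type $\OO^\vee$.
\end{itemize}
\end{prop}

The hypothesis in (i) is also a bound on size. For real Satake parameters and large $p$, it implies that the canonical unramified wavefront set of $\sigma$ is at most the Achar dual of $(\OO^\vee,1)$ \cite{CMO2}. We will not need this.

\begin{proof}
Write $\sigma$ as the Langlands quotient attached to a standard Levi subgroup $\bM$, a tempered representation $\tau$ of $M$, and a strictly dominant exponent $\nu\in X^*(\bM)\otimes\mathbb R$. We first show that
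\begin{equation}\label{eq:exponent}
|\nu|\le|h^\vee/2|.
\end{equation}
The normalized Jacquet module of $\sigma$ along the opposite parabolic subgroup has $\tau\otimes|\cdot|^\nu$ as a quotient. Let $\gamma$ be a cocharacter of the center of $\bM$ which is positive on the simple roots outside $\bM$. By Casselman's theorem on asymptotics \cite[\S4]{Ca}, some smooth matrix coefficient of $\sigma$ has absolute value $q^{n\langle\nu-\rho,\gamma\rangle}$ at $\varpi^{-n\gamma}$ for all large $n$. Since $h^\vee$ is conjugate to $-h^\vee$, the function $\varphi_{h^\vee/2}$ is invariant under inversion. So Lemma \ref{lem:spherical} gives $\langle\nu,\gamma\rangle\le\langle(h^\vee/2)^+,\gamma\rangle$. By homogeneity and continuity, this holds for the real vector $\gamma$ which corresponds to $\nu$ under the inner product. The Cauchy--Schwarz inequality gives (\ref{eq:exponent}).

(i) We may assume that $s\in T^\vee$ and $h^\vee\in\mf a^*$. Write $s=q^{x+iy}$ with $x,y\in\mf a^*$. Then $x$ centralizes the triple, so it is orthogonal to $h^\vee=[e^\vee,f^\vee]$. Thus $|\nu|^2=|x+h^\vee/2|^2=|x|^2+|h^\vee/2|^2$, and (\ref{eq:exponent}) forces $x=0$.

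(ii) Use the standard inner product on $\mf a^*=\mathbb R^n$. By Tadi\'c's classification \cite{Ta}, $\sigma$ is an irreducible product of twisted Speh representations $u(\delta_i,k_i)|\det|^{x_i}$. Here $\delta_i$ is a unitary discrete series of $\mathrm{GL}(m_i,\sfk)$ and $x_i\in\mathbb R$. Let $\kappa$ be the partition of $n$ in which each $k_i$ is repeated $m_i$ times. The coordinates of $\nu$ are the numbers $x_i+\frac{k_i+1}2-j$ for $1\le j\le k_i$, each repeated $m_i$ times. Therefore
\[
|\nu|^2=c(\kappa)+\sum_im_ik_ix_i^2,\qquad c(\kappa):=\tfrac1{12}\sum_j(\kappa_j^3-\kappa_j).
\]
By \cite[II.2]{MW} and the Zelevinsky duals of Speh representations \cite{Ta}, the wavefront set of $\sigma$ is given by the transpose of $\kappa$. So the hypothesis says that $\kappa$ dominates the partition $\kappa'$ of $\OO^\vee$. By strict convexity, $c(\kappa)\ge c(\kappa')=|h^\vee/2|^2$, with equality only if $\kappa=\kappa'$. Now (\ref{eq:exponent}) forces $\kappa=\kappa'$ and $x_i=0$ for all $i$.
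\end{proof}

\subsection{Bounds on size}

From now on $\bX$ is as in Theorem \ref{thm:main}, and $\bP=\bL\bU_P$ is its parabolic subgroup. We write $\pi_X$ for the representation of $G$ on $L^2(X)$.

\begin{prop}\label{prop:WF}
If $\sigma$ is in the support of $L^2(X)$, then $\WF(\sigma)\le d(\OO_X^\vee)$.
\end{prop}

\begin{proof}
Let $\OO$ be maximal, for the $p$-adic closure order, among the orbits with $c_\OO(\sigma)\ne0$. Let $Y\in\OO$. It is enough to show that $Y\in\bG\cdot\mf u_P$.

Choose a lattice $\Lambda\subset\mf g(\sfk)$ with $\psi(\beta(Y,\Lambda))=1$, and let $\Lambda^*$ be its dual lattice. If $\Lambda$ is small enough, then $K_n=\exp(\varpi^n\Lambda)$ is a group for all $n\ge0$, and
\[\log(\exp Z\exp Z')\in Z+Z'+\varpi^{2n}\Lambda\qquad(Z,Z'\in\varpi^n\Lambda).\]
Hence $\theta_n(\exp Z)=\psi(\beta(\varpi^{-2n}Y,Z))$ is a character of $K_n$. By (\ref{eq:LCE}), its multiplicity in $\sigma$ for large $n$ is
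\[
\sum_{\OO'}c_{\OO'}(\sigma)\,\mu_{\OO'}\bigl(\varpi^{-2n}(Y+\varpi^n\Lambda^*)\bigr).
\]
Nilpotent orbits are stable under multiplication by squares. So for large $n$ only orbits with $Y$ in their closure contribute. By maximality, the only nonzero term is that of $\OO$. Thus $\theta_n$ occurs in $\sigma$.

It follows that the idempotent attached to $(K_n,\theta_n)$ is nonzero on $L^2(X)$. So some nonzero locally constant half-density transforms by $\theta_n$. Let $x_n$ be a point where it does not vanish. Then $\theta_n$ is trivial on $\exp(\varpi^n\Lambda\cap\mf g_{x_n})$, which means that
\[Y\in\varpi^n\Lambda^*+\mf g_{x_n}^\perp .\]
Let $n\to\infty$. Theorem \ref{thm:LST}(ii) gives $Y\in\bG\cdot(\mf z(\mf l)+\mf u_P)$. As $Y$ is nilpotent, it lies in $\bG\cdot\mf u_P$.
\end{proof}

We next prove the corresponding bound on Satake parameters. Suppose that $\bX=\bG/\bH$, and work over $\bar\sfk$. Let $\bB'$ be any Borel subgroup and let $y$ be a cocharacter of $\bB'\cap\bH$. Write $\bar y\in X_*(\bT)$ for its image under the canonical map $\bB'\to\bT$. For a $y$-stable subspace $\mf v\subset\mf g$, let $w_y(\mf v)$ be the sum of the weights of $y$ on $\mf v$. Define
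\begin{align*}
\epsilon_{\bB'}(y)&=w_y(\mf b'\cap\mf h)-\tfrac12w_y(\mf b')-\tfrac12w_y(\mf h),\\
E(\bB')&=\{\lambda\in\mf a^*_\CC\mid\langle\lambda,\bar y\rangle=\epsilon_{\bB'}(y)\text{ for all }y\}.
\end{align*}
The set $E(\bB')$ depends only on the $\bH$-conjugacy class of $\bB'$.

\begin{lemma}\label{lem:raising}
For every Borel subgroup $\bB'$, we have $E(\bB')\subset W(\rho_L+\mf a_X^*)$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the dense open set of Borel subgroups $g^{-1}\bB g$ with $g\bH\in\bX^\circ$. Suppose first that $\bB'\in\Omega$. After conjugating the pair $(\bB',\bH)$, we may assume that $\bB'=\bB$ and that $\bH$ is the stabilizer of a point of $\Sigma$. Then $\bB\cap\bH=\bB\cap\bL_0$. As an $\bL_0$-module, $\mf g/\mf h$ is the sum of $\mf u_P$ and a trivial module. So for a cocharacter $y$ of $\bT\cap\bL_0$,
\[\epsilon_\bB(y)=\langle2\rho_L-\rho+\rho_P,y\rangle=\langle\rho_L,y\rangle .\]
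Hence $E(\bB')=\rho_L+\mf a_X^*$ in this case.

Now let $\bB'$ be arbitrary and let $\alpha$ be a simple root. Let $\bP'\supset\bB'$ be the parabolic subgroup of type $\{\alpha\}$. Let $\ell\cong\mathbb P^1$ be the variety of its Borel subgroups, the \emph{$\alpha$-line} through $\bB'$. We claim that
\begin{equation}\label{eq:raise}
E(\bB')\subset W\cdot E(\bB'')\quad\text{for all but finitely many }\bB''\in\ell .
\end{equation}
Let $\bR$ be the identity component of $\bP'\cap\bH$. Let $\bR_0$ and $\bar\bR$ be the kernel and the image of $\bR\to\mathrm{Aut}(\ell)=\mathrm{PGL}(2)$.

Suppose $\dim\bar\bR\le1$. All but finitely many $\bB''$ have finite stabilizer in $\bar\bR$, and then every cocharacter $y$ of $\bB''\cap\bH$ lands in $\bR_0$. Such a $y$ lies in the radical of $\bP'$, so $\bar y$ is the same for $\bB'$ and $\bB''$. It acts trivially on $\mf r/\mf r_0$, on $\mf p'/\mf b'$ and on $\mf p'/\mf b''$, so $\epsilon_{\bB'}(y)=\epsilon_{\bB''}(y)$. Thus $E(\bB')\subset E(\bB'')$.

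Suppose $\dim\bar\bR\ge2$. Then $\bR$ has a dense orbit on $\ell$, and (\ref{eq:raise}) is clear if $\bB'$ lies in it. Otherwise $\bar\bR$ is the Borel subgroup of $\mathrm{PGL}(2)$ which fixes $\bB'$. Let $\bB''\ne\bB'$ and let $y$ be a cocharacter of $\bB''\cap\bH$. It lands in $\bR\subset\bB'$. Its images $\bar y'$ and $\bar y''$, taken with respect to $\bB'$ and $\bB''$, differ by the reflection $s_\alpha$. Put $k=\langle\alpha,\bar y'\rangle$. The line $(\mf b'\cap\mf h)/(\mf b''\cap\mf h)$ has weight $k$, while $w_y(\mf b')-w_y(\mf b'')=2k$. So again $\epsilon_{\bB'}(y)=\epsilon_{\bB''}(y)$, and $E(\bB')\subset s_\alpha E(\bB'')$. This proves (\ref{eq:raise}).

Finally, let $s_{\alpha_1}\cdots s_{\alpha_N}$ be a reduced expression for the longest element of $W$. Put $\Omega_N=\Omega$, and let $\Omega_{i-1}$ be the union of the $\alpha_i$-lines which meet $\Omega_i$. These sets are open, and $\Omega_0$ is the whole flag variety. A line which meets $\Omega_i$ does so in a cofinite set. By (\ref{eq:raise}) and descending induction, the lemma holds on every $\Omega_i$.
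\end{proof}

\begin{prop}\label{prop:satake}
The Satake parameter of an unramified representation in the support of $L^2(X)$ is conjugate to an element of $q^{\rho_L}A_X^\vee$.
\end{prop}

\begin{proof}
The image $\mathcal S$ of $q^{\rho_L}A_X^\vee$ in $T^\vee/W$ is Zariski closed. So it suffices to show that $\pi_X(f)=0$ for every $f\in\mathcal H$ whose transform vanishes on $\mathcal S$. By Lemma \ref{lem:orbits}(i), we may replace $L^2(X)$ by $L^2(G/H)$.

The space $\mathcal D$ of compactly supported, locally constant half-densities on $G/H$ is dense and has countable dimension. Hence, for almost every irreducible representation in the decomposition of $L^2(G/H)$, the space of smooth vectors is a quotient of $\mathcal D$ \cite{Be}. So it is enough to show that $q^\lambda$ maps to $\mathcal S$ whenever $\sigma_\lambda$ is a quotient of $\mathcal D$.

After conjugating $\lambda$ by $W$, we may embed $\sigma_\lambda$ in $i(\chi_\lambda)$. We obtain a nonzero invariant functional on $i(\chi_\lambda^{-1})\otimes\mathcal D$, which is the space of compactly supported sections of a line bundle on $G/B\times G/H$. By \cite[Theorems 6.9 and 6.15]{BZ}, some $G$-orbit also carries a nonzero invariant functional. Let $(\bB',H)$ be a point of this orbit. Its stabilizer $B'\cap H$ must act on the fibre of the line bundle as it does on densities along the orbit. That is,
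\[
\chi_\lambda^{-1}\,|\det{}_{\mf b'}|^{1/2}\,|\det{}_{\mf h}|^{1/2}=|\det{}_{\mf b'\cap\mf h}|\qquad\text{on }B'\cap H.
\]
A maximal $\sfk$-torus $\bT'$ of $\bB'\cap\bH$ maps isomorphically to a subtorus of $\bT$. Evaluating at $\varpi^y$ gives $q^{\langle\lambda,\bar y\rangle}=q^{\epsilon_{\bB'}(y)}$ for all $y\in X_*(\bT')$. The lattice $X_*(\bT')$ is a direct summand of $X_*(\bT)$, and every cocharacter of $\bB'\cap\bH$ is conjugate into $\bT'$. So we can change $\lambda$, without changing $q^\lambda$, to an element of $E(\bB')$. Now apply Lemma \ref{lem:raising}.
\end{proof}

\subsection{An inequality for reductive subgroups}

For a cocharacter $a$ of a subgroup $\bH$, let $m(a)$ be the sum of the positive weights of $a$ on $\mf h$, counted with multiplicity.

\begin{prop}\label{prop:inequality}
Let $\bX=\bG/\bH$, where the identity component of $\bH$ is reductive. Let $a$ be a cocharacter of $\bH$, and let $\gamma$ be the dominant cocharacter of $\bT$ conjugate to it. Then
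\[m(a)\le\langle\rho+\rho_L^+,\gamma\rangle .\]
\end{prop}

When $\bL$ is a torus, this is the inequality $\rho_{\mf h}\le\rho_{\mf g/\mf h}$ of Benoist and Kobayashi, which they obtained using classification \cite{BK3}.

\begin{proof}
We work over $\CC$. For generic $x\in\bX$, the map $\mf u_P\to T_x\bX$ is injective and has the same image as $\mf u\to T_x\bX$. This is all we use about $\bP$, and it persists when $\bH$ is replaced by its identity component. So assume that $\bH$ is connected. Then $\bX$ is affine and has an invariant volume form.

Let $\eta$ be the contraction of this volume form with the vector fields given by a basis of $\mf u_P$. It is a nonzero regular differential form, and
\[b^*\eta=\det(\mathrm{Ad}(b)^{-1}|_{\mf u_P})\,\eta\qquad(b\in\bB).\]
In particular $\eta$ is $\bU$-invariant. Its contraction with any vector field from $\mf u$ vanishes generically, hence everywhere. Therefore, for a smooth variety $Y$ and morphisms $v:Y\to\bU$ and $z:Y\to\bX$,
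\begin{equation}\label{eq:basic}
(v\cdot z)^*\eta=z^*\eta .
\end{equation}

For $x\in\bX$, put
\[\Gr_x=\{g\,\bG(\CC[[t]])\mid g^{-1}x\in\bX(\CC[[t]])\}.\]
This set is closed in $\Gr$, as one sees from a closed equivariant embedding of $\bX$ in a $\bG$-module. Let $x_0$ be the base point of $\bX$, and let $Z$ be the closure of the $\bH(\CC[[t]])$-orbit of $t^a$. Then $Z$ is irreducible of dimension $m(a)$, and
\[gZ\subset\Gr^{\le\gamma}\cap\Gr_{gx_0}\qquad(g\in\bG).\]
Apply Lemma \ref{lem:chain} to each $gZ$. Only finitely many $\mu$ can occur. So there is one $\mu$ in the convex hull of $W\gamma$ such that
\begin{equation}\label{eq:dim}
m(a)\le\langle\rho,\gamma-\mu\rangle
\end{equation}
and the variety $\{(g,p)\mid p\in gZ\cap S_\mu\}$ dominates $\bG$. Let $Y$ be a smooth, affine, irreducible, locally closed subvariety which still dominates $\bG$.

For $y=(g,p)\in Y$, put $x(y)=gx_0$ and write $p=t^\mu v_y(t)$, with $v_y\in\bU(\CC[t^{-1}])$ depending algebraically on $y$. Consider the morphism
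\[F:Y\times\mathbb G_m\to\bX,\qquad F_t(y)=v_y(t)^{-1}\,t^{-\mu}\,x(y).\]
For each $y$ it is regular at $t=0$, because $p\in\Gr_{x(y)}$. Since $\bX$ is affine and $Y$ is reduced, $F$ extends to $Y\times\mathbb A^1$. So $F_t^*\eta$ is a polynomial in $t$ whose coefficients are forms on $Y$. On the other hand, (\ref{eq:basic}) gives
\[F_t^*\eta=t^{\langle2\rho_P,\mu\rangle}\,x^*\eta .\]
The form $x^*\eta$ is nonzero, because $x:Y\to\bX$ is dominant. Hence $\langle\rho_P,\mu\rangle\ge0$.

Now (\ref{eq:dim}) gives $m(a)\le\langle\rho,\gamma\rangle-\langle\rho_L,\mu\rangle$. Since $-\rho_L\in W\rho_L$ and $\mu$ is in the convex hull of $W\gamma$, we have $-\langle\rho_L,\mu\rangle\le\langle\rho_L^+,\gamma\rangle$.
\end{proof}

\subsection{Bounds on decay}

\begin{theorem}\label{thm:decay}
For every nonnegative $f\in\mathcal H$, we have $\|\pi_X(f)\|\le\hat f(\rho_L)$.
\end{theorem}

\begin{proof}
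We use induction on the semisimple rank of $\bG$. By Lemma \ref{lem:orbits}(i), it suffices to bound $f$ on $\pi=L^2(G/H)$, where $\bG/\bH$ has Levi subgroup $\bL$. Let $F_n$ be as in Lemma \ref{lem:radius}. It is nonnegative, and $\hat F_n(\rho_L)=\hat f(\rho_L)^{2n}$ because $-\rho_L\in W\rho_L$.

\smallskip
\emph{Case 1: the identity component of $\bH$ is reductive.} Then $G/H$ has an invariant measure. Let $v$ be the characteristic function of a $K$-orbit. After conjugating $\bH$, we may assume that this orbit contains the base point. Then $\langle\pi(F_n)v,v\rangle$ is a fixed multiple of $\int_HF_n$.

Let $\mathbf A$ be a maximal split torus of $\bH$. By the Cartan decomposition, there is a compact set $C\subset H$ such that
\[
H=\bigcup_{a\in X_*(\mathbf A)}C\varpi^aC,\qquad \mathrm{vol}_H(C\varpi^aC)=O(q^{m(a)}).
\]
An element $h\in C\varpi^aC$ lies in $K\varpi^{\gamma'}K$ for some dominant $\gamma'$ within a bounded distance of the dominant conjugate of $a$. Since $F_n\ge F_n(h)1_{\gamma'}$, Lemma \ref{lem:spherical} and Proposition \ref{prop:inequality} give
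\[
F_n(h)\le\hat F_n(\rho_L)\,q^{-\langle\rho+\rho_L^+,\gamma'\rangle}=O\bigl(\hat F_n(\rho_L)\,q^{-m(a)}\bigr),
\]
uniformly in $n$ and $a$. The support of $F_n$ meets $C\varpi^aC$ for only $O(n^{\dim\mathbf A})$ values of $a$. Hence
\[\langle\pi(F_n)v,v\rangle=O\bigl(n^{\dim\mathbf A}\,\hat f(\rho_L)^{2n}\bigr),\]
and Lemma \ref{lem:radius} applies.

\smallskip
\emph{Case 2: the unipotent radical $\mathbf V$ of $\bH$ is nontrivial.} By \cite{BT}, there is a proper parabolic $\sfk$-subgroup $\bQ\supset\bH$ whose unipotent radical $\bN$ contains $\mathbf V$. Since $\sfk$ has characteristic zero, there are Levi decompositions $\bH=\bH_0\mathbf V$ and $\bQ=\bM\bN$ over $\sfk$ with $\bH_0\subset\bM$. After conjugation, $\bQ$ and $\bM$ are as in Lemma \ref{lem:orbits}(ii).

Let $\mf n=\mf n^1\supset\dots\supset\mf n^{r+1}=0$ be the descending central series. Choose an $\bH_0$-stable complement $\mf e_j$ to $(\mf v\cap\mf n^j)+\mf n^{j+1}$ in $\mf n^j$, and put $\mf e=\bigoplus\mf e_j$. The map
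\[(e_1,\dots,e_r)\mapsto\exp(e_r)\cdots\exp(e_1)\mathbf V\]
is an $\bH_0$-equivariant isomorphism $\mf e\to\bN/\mathbf V$. In these coordinates, an element of $N$ adds to each $e_j$ a polynomial in $e_1,\dots,e_{j-1}$. In particular it preserves volume. Let $\Lambda=\bigoplus\Lambda_j$, where $\Lambda_j$ is a lattice in $\mf e_j(\sfk)$, and let $l\in H_0$ and $u\in N$. The intersection of $\Lambda_j$ with a translate of $l\Lambda_j$ is empty or a coset of $\Lambda_j\cap l\Lambda_j$. Integrating over $e_r,\dots,e_1$ in this order, we get
\begin{equation}\label{eq:box}
\mathrm{vol}(ul\Lambda\cap\Lambda)\le\mathrm{vol}(l\Lambda\cap\Lambda).
\end{equation}

Put $R=H_0N$. Let $\tau$ be the representation of $R$ on $L^2(R/H)=L^2(\mf e(\sfk))$, so that $\pi=\Ind_R^G\tau$. Let $\tau_0$ be the representation on the same space in which $H_0$ acts as before and $N$ acts trivially. Any $v\in C_c^\infty(\mf e(\sfk))$ satisfies $|v|\le v_0$, where $v_0$ is a multiple of the characteristic function of some $\Lambda$. By (\ref{eq:box}),
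\[|\langle\tau(x)v,v\rangle|\le\langle\tau_0(x)v_0,v_0\rangle\qquad(x\in R).\]

This inequality survives induction. Indeed, a function $\phi\in C_c^\infty(G)$ and a vector $v$ define a vector $[\phi,v]$ of the induced representation, whose diagonal matrix coefficient at $g$ is
\[\int_R(\phi^**\delta_g*\phi)(x)\,\langle\tau(x)v,v\rangle\,dx .\]
Here $dx$ is the geometric mean of a left and a right Haar measure. The vectors $[\phi,v]$ with $\phi\ge0$ span a dense subspace. Put $\pi_0=\Ind_R^G\tau_0$. For $\phi\ge0$ we obtain
\[\langle\pi(F_n)[\phi,v],[\phi,v]\rangle\le\langle\pi_0(F_n)[\phi,v_0],[\phi,v_0]\rangle=O(\|\pi_0(f)\|^{2n}).\]
So $\|\pi(f)\|\le\|\pi_0(f)\|$ by Lemma \ref{lem:radius}.

Let $\bY$ be the $\bM$-variety $\bQ/\bH=\bM\times_{\bH_0}\mf e$. By induction in stages, $\pi_0$ is parabolically induced from the subrepresentation $L^2(M\times_{H_0}\mf e(\sfk))$ of $L^2(Y)$. On $K$-fixed vectors, $f$ acts through its constant term $f^Q$. This is a nonnegative element of the spherical Hecke algebra of $M$, with the same transform as $f$. By Lemma \ref{lem:orbits}(ii) and the induction hypothesis,
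\[\|\pi_0(f)\|\le\|\pi_Y(f^Q)\|\le\hat f(\rho_L).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We take a principal triple in $\mf l^\vee$ with $h^\vee/2=\rho_L$. Part (i) is Proposition \ref{prop:WF}.

For (ii), let $v,w$ be unit vectors of $\sigma$ fixed by an open subgroup $J\subset K$. Let $e_J$ and $e_K$ be the idempotents of $J$ and $K$, so that $0\le e_J\le[K:J]e_K$. The operators $\pi_X(g)$ preserve positivity. Hence, by Theorem \ref{thm:decay},
\begin{align*}
|\langle\sigma(g)v,w\rangle|&\le\|\pi_X(e_J*\delta_g*e_J)\|\\
&\le[K:J]^2\,\|\pi_X(e_K*\delta_g*e_K)\|\le[K:J]^2\,\varphi_{\rho_L}(g).
\end{align*}

The torus $A_X^\vee$ centralizes the triple. So (iii) follows from (ii), Proposition \ref{prop:satake} and Proposition \ref{prop:extremal}(i). Part (iv) follows from (i), (ii) and Proposition \ref{prop:extremal}(ii).
\end{proof}

\begin{cor}\label{cor:tempered}
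Suppose $X\ne\emptyset$. Then $L^2(X)$ is tempered if and only if $\bL_X$ is a torus.
\end{cor}

\begin{proof}
If $\bL_X$ is a torus, the function in Theorem \ref{thm:main}(ii) is Harish-Chandra's function $\Xi=\varphi_0$. So every member of the support is tempered. Conversely, $L^2(X)$ has nonzero $K$-fixed vectors, so its support contains an unramified representation. By Theorem \ref{thm:main}(iii), this representation is tempered only if $\OO_X^\vee=0$.
\end{proof}

\subsection{Restriction, induction and tensor products}

Let $\bQ$ be a parabolic subgroup of $\bG$ with Levi factor $\bM$, and let $\chi$ be a unitary character of $(\bQ/[\bQ,\bQ])(\sfk)$. Let $\OO^\vee$ be the orbit of a principal nilpotent element of $\mf m^\vee$. We call a subrepresentation of $\Ind_Q^G\chi$ \emph{degenerate of type $\OO^\vee$}. The trivial representation is degenerate. For a product of general linear groups, every unramified representation of Arthur type $\OO^\vee$ is degenerate of type $\OO^\vee$.

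\begin{cor}\label{cor:operations}
Let $\iota:\bH\to\bG$ be a homomorphism of split connected reductive groups. Let $\Pi$ be one of the following:
\begin{itemize}
\item[(a)] $\pi\circ\iota$, where $\pi$ is a degenerate representation of $G$;
\item[(b)] $\Ind_H^G\pi$, where $\iota$ is a closed embedding and $\pi$ is a degenerate representation of $H$;
\item[(c)] $\pi_1\otimes\pi_2$, where $\pi_1$ and $\pi_2$ are degenerate representations of $G$.
\end{itemize}
Then the unramified representations in the support of $\Pi$ are of a single Arthur type, which depends only on $\iota$ and on the given types. If $\Pi$ is a representation of $\mathrm{GL}(n,\sfk)$, its whole support is of this type.
\end{cor}

\begin{proof}
Case (c) is case (a) for the diagonal embedding. In (a) and (b), let $\pi$ be attached to $(\bQ,\chi)$, and put $\bQ'=[\bQ,\bQ]$. The character $\chi$ is weakly contained in the regular representation of the abelian group $Q/Q'$. Restriction and induction preserve weak containment. So the support of $\Pi$ lies in that of $L^2(X)$ for $\bX=\bG/\bQ'$, regarded as an $\bH$-variety in (a) and as a $\bG$-variety in (b). Theorem \ref{thm:main} gives the claim with the orbit $\OO_X^\vee$, which does not depend on $\chi$.

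It remains to see that this orbit depends only on the type of $\pi$. The type determines the conjugacy class of $\bM$. This class determines the representation $\pi'$ unitarily induced from the trivial character of $Q$, up to equivalence. The representation $\Pi$ formed from $\pi'$ has nonzero spherical vectors, so its support determines $\OO_X^\vee$.
\end{proof}

\section{Example (split $E_8$)}

Let $\bG$ be split of type $E_8$, let $\bH$ be the derived group of a Levi subgroup of type $E_7$, and let $\bX=\bG/\bH$. For reductive $\bH$, the group $\bL_0$ is the generic stabilizer of $\bH$ on $\mf g/\mf h$ \cite{Kn1}. Here $\mf g/\mf h$ is the sum of two copies of the $56$-dimensional module and three trivial modules, and the generic stabilizer has Lie algebra $\mf{so}(8)$ \cite{El}. Thus
\[\OO_X^\vee=D_4,\qquad\dim A_X^\vee=4.\]
The generic $\bB$-orbits have dimension $108+4=112$, while $\dim\bX=115$. So $\bX$ is not spherical.

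In Bourbaki's numbering, $\rho_L^+=\omega_7+\omega_8$. Table \ref{table:E8} lists the values of $\rho$ and $\rho_L^+$ on the fundamental coweights.

\begin{table}[h]
\begin{tabular}{|c|c|c|c|c|c|c|c|c|}\hline
$i$&1&2&3&4&5&6&7&8\\\hline
$\langle\rho,\omega_i^\vee\rangle$&46&68&91&135&110&84&57&29\\\hline
$\langle\rho_L^+,\omega_i^\vee\rangle$&6&9&12&18&15&12&9&5\\\hline
\end{tabular}
\medskip
\caption{Exponents for $E_8/E_7$.}\label{table:E8}
\end{table}

Let $a$ be a coroot of $\bH$. Its positive weights on $\mf h$ are $2$, once, and $1$, with multiplicity $32$. So $m(a)=34$. The dominant conjugate of $a$ is $\omega_8^\vee$, and Proposition \ref{prop:inequality} reads $34\le29+5$. Hence the inequality is sharp here.

By Theorem \ref{thm:main}(iii), each unramified representation in the support of $L^2(X)$ has Satake parameter $sq^{\rho_L}$, with $s$ in a compact torus of dimension $4$. The largest ratio of the last two rows of Table \ref{table:E8} is $5/29$. By Theorem \ref{thm:main}(ii) and Lemma \ref{lem:spherical}, the smooth matrix coefficients of every member of the support therefore lie in $L^r(G)$ for all $r>29/12$. Finally, suppose that a member of the support has unipotent cuspidal support and infinitesimal character $q^{\rho_L}$. By Theorem \ref{thm:main}(i), it belongs to the weak Arthur packet attached to $D_4$ in \cite{CMO1}.

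\end{document}
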